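# Endpoint integrability of m-subharmonic functions and the critical Sobolev inequality for the complex Hessian operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le m<n$. We prove that $m$-subharmonic functions, for any Hermitian metric, lie locally in weak $L^{nm/(n-m)}$ and in $W^{1,q}$ for all $q<2$. Both statements are optimal. We deduce the volume–capacity inequality with the critical exponent $n/(n-m)$, and the Sobolev inequality for the complex Hessian energy with the critical exponent $n(m+1)/(n-m)$.

## 1. Introduction

Fix $2\le m<n$, and put
$$a=\frac{2n}{m}-2,\qquad q_0=\frac{2n-2}{a}=\frac{m(n-1)}{n-m}>m .$$
Let $\beta=dd^c|z|^2$ and $H_m(u)=(dd^cu)^m\wedge\beta^{n-m}$. On a bounded $m$-hyperconvex domain $\Omega$ we use the following objects from [Lu].

- $\operatorname{Cap}_m(E,\Omega)$ is the supremum of $\int_EH_m(v)$ over $m$-subharmonic functions $0\le v\le1$.
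- $\mathcal E^0_m$ consists of the bounded $m$-subharmonic functions with zero boundary values and finite Hessian mass.
- $\mathcal E^p_m$ consists of the decreasing limits of sequences in $\mathcal E_m^0$ with bounded energy $e_p(u)=\int(-u)^pH_m(u)$.

### Previous results

Błocki [B] proved that $m$-subharmonic functions are in $L^p_{\rm loc}$ for $p<n/(n-m)$, and conjectured this for $p<nm/(n-m)$. The conjecture was proved for compact singularities by Dinew–Kołodziej [DK], and in the Cegrell class by Åhag–Czyż [AC]. A recent preprint [O] proves it in full, also for Hermitian metrics. I have seen only its abstract and excerpts, which state the open range $p<nm/(n-m)$. No result of [O] is used here.

Dinew and Kołodziej proved $|E|\le C\operatorname{Cap}_m(E,\Omega)^\lambda$ for $\lambda<n/(n-m)$. Åhag and Czyż proved $\|u\|_{L^r}^{m+p}\le Ce_p(u)$ for $r<n(m+p)/(n-m)$. Wang and Zhou [WZ] showed that inequalities of these two types are equivalent. All these exponents are subcritical.

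For real Hessians, the critical Sobolev inequality is due to X.-J. Wang [W]. The reflections used in the real theory do not preserve the complex operator. For $m=n$, the critical exponential inequalities were recently proved in [DWWZ].

### New results

**Theorem A.** Let $\omega$ be a smooth Hermitian metric on a domain $\Omega\subset\mathbb C^n$, and let $K\subset\Omega$ be compact. Let $u$ be $m$-subharmonic for $\omega$, with $\|u\|_{L^1(\Omega)}\le1$. The following hold with constants independent of $u$.

1. For all $t>0$,
$$|K\cap\{|u|>t\}|\le C\,t^{-nm/(n-m)}.$$
More generally, let $2n-2<\alpha\le2n$, and let $\nu$ be a positive measure with $\nu(B(x,r))\le r^\alpha$ for all balls. Then $\nu(K\cap\{|u|>t\})\le C_\alpha t^{-\alpha/a}$.
2. $\|\nabla u\|_{L^q(K)}\le C_q$ for $1\le q<2$.

The function $-|z|^{-a}$ attains the decay rate in the volume estimate. The function $\log|z_1|$ shows that $\alpha=2n-2$ and $q=2$ are not allowed.

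**Theorem B.** Let $\Omega\subset\mathbb C^n$ be bounded and $m$-hyperconvex. The following hold with constants independent of $\Omega$.

1. $|E|\le C\operatorname{Cap}_m(E,\Omega)^{n/(n-m)}$ for every Borel set $E\subset\Omega$.
2. If $p>0$, $r=n(m+p)/(n-m)$ and $u\in\mathcal E^p_m$, then
$$\|u\|_{L^r(\Omega)}^{m+p}\le C\int_\Omega(-u)^pH_m(u).$$
The same holds with the stronger Lorentz norm $L^{r,m+p}$.
3. If $0\le f\in L^s(\Omega)$ and $1<s<n/m$, then $H_m(u)=f\,dV$ has a unique solution in $\mathcal E^p_m$ for $p=nm(s-1)/(n-ms)$. It satisfies $\|u\|_{nms/(n-ms)}\le C\|f\|_s^{1/m}$.

These inequalities are dilation invariant, so their exponents are optimal. We do not determine the best constants.

### Method

Like [Lu], which follows Cegrell, we control a singular function through the Hessian masses of regular approximants. For a general $m$-subharmonic function these masses are unbounded. We show in §3 that they grow more slowly than any power of the smoothing scale. In §5 we modify the function so that a given cluster of singularities is kept while the mass becomes bounded. Together these steps give a scale-invariant estimate (§6). The capacity estimate and variational existence theorem of [Lu] then yield Theorem B.

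The reduction to sparse sets in §6 is modelled on Tao's $\varepsilon$-removal argument [T]. Lemma 8 was suggested by Savin's measure estimate [S].

## 2. Preliminaries

### The cone

Let $\Gamma=\Gamma_m$ be the closed cone of Hermitian matrices with $\sigma_1,\dots,\sigma_m\ge0$. We use these standard facts.

- $\Gamma$ is convex and contains the semipositive matrices. Its interior is $\Gamma\cap\{\sigma_m>0\}$, and $\sigma_m^{1/m}$ is superadditive on it.
- On $\Gamma$ we have $|X|\le\operatorname{tr}X$, because $\sigma_2\geq0$. Moreover, for $k\le m$, $\sigma_k>0$ implies $\sigma_j>0$ for $j<k$.
- If the eigenvalue vector $\lambda$ lies in $\Gamma_k$, then the vector $\lambda|i$ obtained by deleting $\lambda_i$ lies in $\Gamma_{k-1}$.
- A real vector of length at least $k$ with $\sigma_{k-1}=\sigma_k=0$ has at most $k-2$ nonzero entries.
- A matrix in $\Gamma$ of rank at most $m$ is semipositive.

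A *face* will mean a set $F=\Gamma\cap\{\operatorname{tr}(\Lambda X)=0\}$, where $\Lambda\ne0$ is Hermitian and $\operatorname{tr}(\Lambda X)\ge0$ on $\Gamma$. Faces lie in $\partial\Gamma$ and cover it. The next lemma is related to results of Renegar [R].

**Lemma 1.** Every face either consists of semipositive matrices or is a ray.

*Proof.* Note that $\Lambda\ge0$. Suppose first that $\Lambda e=0$ for some $e\neq0$, and let $X\in F$. Then $X+tee^*\in F$ for $t\ge0$. Differentiating $\sigma_m(X+tee^*)=0$ in an eigenbasis of $X$ gives $\sum_i\sigma_{m-1}(\lambda|i)|e_i|^2=0$. So $\sigma_{m-1}(\lambda|i)=0$ for some $i$, and then $\sigma_m(\lambda|i)=\sigma_m(\lambda)=0$. Hence $X$ has rank at most $m-1$, and $X\ge0$.

Now suppose that $\Lambda>0$ and that $F$ contains two matrices spanning a plane $\Pi$. The polynomial $\sigma_m$ vanishes on $\Pi$. The cone $\Gamma\cap\Pi$ contains no line, so it has a relative boundary point $X\ne0$. We must have $\sigma_{m-1}(X)=0$, since otherwise $X$ would be a relative interior point. Thus $X\ge0$, which contradicts $\operatorname{tr}(\Lambda X)=0$. ∎

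### Functions

Write $A(u)=(u_{j\bar k})$. A smooth $u$ is $m$-subharmonic ($m$-sh) for $\omega$ if $A(u)(z)$ lies in the cone $\Gamma_{\omega(z)}$ defined by eigenvalues relative to $\omega(z)$. On small balls, of size depending only on $\omega$, every $m$-sh function is a decreasing limit of smooth ones. This follows from convolution for $\beta$, and from [GN] in general.

We write $\widetilde\max$ for a regularized maximum with a sufficiently small parameter. It dominates the maximum, and equals it where the two arguments differ by more than the parameter. Its complex Hessian is a convex combination of the two Hessians plus a semipositive matrix.

Call $\omega$ *admissible* if $\beta/2\le\omega\le2\beta$ and the first two derivatives of its coefficients are bounded by $1$. Every metric is locally admissible after an affine change of coordinates and multiplication by a constant. Admissibility is preserved when small balls are rescaled to unit size. From now on metrics are admissible, radii are bounded, and constants are uniform in $\omega$.

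Put $\mu=|A(u)|\,dV$. This measure is comparable to $\Delta_\omega u\,dV$. Integration by parts and [GT, Theorems 8.18 and 9.20] give
$$\sup_{B_r}u^++r^{2-2n}\mu(B_r)\le Cr^{-2n}\int_{B_{2r}}|u|,\tag{1}$$
$$r^{-2n}\int_{B_{2r}}|u|\le C\inf_{B_r}|u|\qquad\text{if }u\le0\text{ on }B_{4r}.\tag{2}$$

**Lemma 2.** Let $U\Subset V$ be bounded convex domains, and let $u$ be $m$-sh on $V$ with $\mu(V)<\infty$. There is a pluriharmonic $h$ with $u-h\le0$ on $U$ and $\|u-h\|_{L^1(U)}\le C\mu(V)$.

*Proof.* We may assume $\mu(V)=1$. Write $u=u_1+u_2$, where $u_1$ is the Newton potential of $1_V\Delta u$ and $u_2$ is harmonic. Then $\|u_1\|_{L^1(V)}\le C$. The coefficients of $dd^cu_2$ are harmonic and bounded as distributions, so they are bounded in $C^\infty(V)$.

The operator $dd^c$ maps $C^\infty(V)$ onto the Fréchet space of closed real $(1,1)$-forms. By the open mapping theorem, $|u_2-h|\le C$ on a fixed neighbourhood of $\overline U$, for some pluriharmonic $h$. Now use (1) and add a constant to $h$. ∎

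**Lemma 3.** Let $v$ be smooth and $m$-sh, and let $\sigma_k(v)$ be computed relative to $\omega$. For $1\le k\le m$ and any cutoff $\chi\geq0$,
$$\int\chi\,\sigma_k(v)\le C\int(\chi+|D\chi|+|D^2\chi|)\,|v|\,\sigma_{k-1}(v).\tag{3}$$
Consequently,
$$\int_{B_r}\sigma_k(v)\le Cr^{2n-2k}\sup_{B_{2r}}|v|^k.\tag{4}$$

*Proof* (compare [KN]). If $\lambda\in\Gamma_{j+1}$, then $0\le\sigma_j(\lambda|i)\le\sum_l\sigma_j(\lambda|l)=(n-j)\sigma_j(\lambda)$. Therefore
$$|\lambda_i|\,\sigma_{j-1}(\lambda|i)=|\sigma_j(\lambda)-\sigma_j(\lambda|i)|\le n\sigma_j(\lambda).$$
By induction, every product of $j$ entries with distinct indices is at most $C\sigma_j(\lambda)$ in modulus. So $|(dd^cv)^{k-1}|\le C\sigma_{k-1}(v)$. Now (3) follows from
$$\int\chi\,(dd^cv)^k\wedge\omega^{n-k}=\int v\,(dd^cv)^{k-1}\wedge dd^c(\chi\omega^{n-k}).$$
Iterating (3) gives (4). ∎

## 3. The Hessian mass of mollifications

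In this section $\omega=\beta$, and $u$ need not be smooth. Fix a smooth, radially nonincreasing mollifier $\eta$ that is positive exactly on $B_1$. Put
$$u_r=u*\eta_r,\qquad t_r=r^2\sigma_1(u_r),\qquad w_r=r^2\sigma_m(u_r)^{1/m}.$$
The measure $A(u)$ is $\Gamma$-valued, so increasing the kernel increases each $\sigma_k$ with $k\le m$. Hence
$$\sigma_k(u_s)\le C\sigma_k(u_r)\quad(r/16\le s\le r),\qquad w_r(x)\le Cw_{2r}(y)\quad(|x-y|\le r/2).\tag{5}$$

**Lemma 4.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, whenever $u$ is $m$-sh near $\overline B(x,r)$,
$$t_{r/2}(x)\le2^\varepsilon t_r(x)\qquad\text{or}\qquad t_r(x)\le C_\varepsilon w_r(x).$$

*Proof.* Suppose not. After rescaling, there is a sequence of $m$-sh functions with $t_1(0)=1$, $t_{1/2}(0)>2^\varepsilon$ and $w_1(0)\to0$. Along a subsequence, their Hessians converge weakly on $B_1$ to a $\Gamma$-valued measure $T$, which is closed as a $(1,1)$-current. The quantities $t_r$ at the origin make sense for $T$, and
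$$t_1(T)\le1<2^\varepsilon\le t_{1/2}(T).\tag{6}$$

For each cutoff $0\le\chi\le1$ in $B_1$, superadditivity gives $\sigma_m(\int\chi\eta\,dT)=0$. Thus $\int\eta\,dT$ lies in a face $F$, defined by some $\Lambda$. The positive measure $\operatorname{tr}(\Lambda T)$ then vanishes on $B_1$, so $T$ is $F$-valued.

We claim that $s^{2-2n}\operatorname{tr}T(B_s)$ is nondecreasing. If $F$ consists of semipositive matrices, this is Lelong's monotonicity for closed positive currents. Otherwise Lemma 1 gives $T=X\lambda$, where $\lambda$ is a positive scalar measure and $X$ has rank at least two. Diagonalize $X$. Closedness gives $X_{j\bar j}\,\partial_l\lambda=0$ for $j\ne l$. So $\lambda$ has constant density, and the claim holds again.

It follows that
$$t_r(T)=\int_0^1(-\eta'(s))\,r^{2-2n}\operatorname{tr}T(B_{rs})\,ds$$
is nondecreasing in $r$. This contradicts (6). ∎

For the rest of this section, $u$ is $m$-sh on $\Omega$ with $\|u\|_{L^1(\Omega)}\le1$, and $K\subset\Omega$ is compact. Put $\delta_K=\min(1,\operatorname{dist}(K,\partial\Omega))$, and let $0<r\le\delta_K/2$.

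**Proposition 5.** For $1\le k\le m$ and $\varepsilon>0$, we have $\int_K\sigma_k(u_r)\le Cr^{-\varepsilon}$.

*Proof.* The case $k=1$ follows from (1). An $m$-sh function is $(m-1)$-sh, so by induction on $m$ we may assume the result for all $k<m$.

Put $r_0=\delta_K/100$, and let $K'$ be the closed $r_0$-neighbourhood of $K$. By (5) it suffices to consider scales of the form $2^{-j}r_0$. All sums below run over such scales $\rho\in[r,r_0]$.

Let $Z_\rho=\{t_\rho\le C_\varepsilon w_\rho\}$. For $x\in K$, iterate Lemma 4 downwards from the smallest $\rho\ge r$ with $x\in Z_\rho$, using (5) for the first step. If there is no such $\rho$, start from $r_0$. This gives
$$t_r\le Cr^{-\varepsilon}\Big(1+\sum_\rho1_{Z_\rho}t_\rho\Big)\quad\text{on }K.\tag{7}$$
The function $\eta_{2r}-\eta_r$ is the Laplacian of a function supported in $\overline B_{2r}$ and bounded by $Cr^{2-2n}$. So $|u_r-u_{2r}|\le Ct_{4r}$. Summing (7) over scales, we obtain
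$$|u_r|\le Cr^{-2\varepsilon}\Big(1+\sum_\rho1_{Z_\rho}t_\rho\Big)\quad\text{on }K.\tag{8}$$

Next we show that, for $1\le k<m$, $\tau>0$ and $r\le\rho$,
$$\int_{K\cap Z_\rho}t_\rho^\tau\,\sigma_k(u_r)\le Cr^{-\varepsilon}\rho^{-2k}\int_{K'}w_{2\rho}^{\tau+k}.\tag{9}$$
If $r\ge\rho/16$, this holds pointwise by (5). Otherwise, cover $K\cap Z_\rho$ by balls $B=B(y,\rho/16)$ with bounded overlap and centres $y\in K\cap Z_\rho$. Apply Lemma 2 to $B(y,\rho/4)\Subset B(y,\rho/2)$, and then the rescaled induction hypothesis. This gives
$$\int_B\sigma_k(u_r)\le Cr^{-\varepsilon}|B|\Big(\frac{\mu(B(y,\rho/2))}{\rho^{2n}}\Big)^k\le Cr^{-\varepsilon}|B|\,\rho^{-2k}t_\rho(y)^k.$$
On $B\cap Z_\rho$, and in particular at $y$, we have $t_\rho\le C\inf_Bw_{2\rho}$ by (5). Summing over the balls proves (9).

Let $\chi$ be a cutoff supported in $K$. Combining (3), (8) and (9) with $(\tau,k)=(1,m-1)$ yields
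$$\int\chi\,\sigma_m(u_r)\le Cr^{-3\varepsilon}\Big(1+\sum_\rho\rho^2\int_{K'}\sigma_m(u_{2\rho})\Big).$$
Suppose that the mass of $\sigma_m(u_r)$ is $O(r^{-\gamma})$ on every compact set. The last inequality shows that the same holds with $\gamma$ replaced by $\max(\gamma-2,0)+4\varepsilon$. The bound is trivial for $\gamma=2nm$. Since $\varepsilon$ is arbitrary, finitely many iterations finish the proof. ∎

**Proposition 6.** For $q>q_0$ and $\varepsilon>0$, we have $\int_K(r^at_r)^q\le Cr^{2n-\varepsilon}$.

*Proof.* On compact sets, Proposition 5 gives $\int w_\rho^m\le C\rho^{2m-\varepsilon}$. By (5) it also gives $\sup w_\rho\le C\rho^{-a-\varepsilon}$. Since $q>m$, $am=2n-2m$ and $\varepsilon$ is arbitrary, it follows that $\int w_\rho^q\le C\rho^{2n-aq-\varepsilon}$.

Write $t_r^q=r^2\sigma_1(u_r)\,t_r^{q-1}$. Bound the last factor by (7), and apply (9) with $(\tau,k)=(q-1,1)$. We get
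$$\int_Kt_r^q\le Cr^{2-(q+2)\varepsilon}\Big(1+\sum_\rho\rho^{2n-2-aq}\Big)\le Cr^{2n-aq-(q+2)\varepsilon},$$
because $aq>2n-2$. ∎

## 4. Hermitian metrics

In §§4–6, $P$ is a dyadic cube in $\mathbb R^{2n}$ of side $\ell(P)\le1$. The function $u$ is smooth and $m$-sh for an admissible metric near the closure of the concentric cube $3P$. For dyadic $Q\subset P$, define the density
$$\Theta(Q)=\ell(Q)^{a+2-2n}\mu(3Q).$$
Let $\mathcal D_s(P)$ be the set of dyadic subcubes of $P$ of side $s$.

**Proposition 7.** For $q>q_0$ and $\varepsilon>0$,
$$\sum_{Q\in\mathcal D_s(P)}\Theta(Q)^q\le C\,(\ell(P)/s)^\varepsilon\,\Theta(P)^q.$$

*Proof.* We claim that there is $C_1$ with the following property. For each small dyadic $\kappa$, the estimate holds with constant $C_1$ whenever $s=\kappa\ell(P)$ and $\ell(P)\le\ell_0(\kappa)$.

Fix $\kappa$, and take any sequence $(P_j,\omega_j,u_j)$ with $\ell(P_j)\to0$. Rescale $P_j$ to a unit cube $P$, and normalize so that $\Theta(P)=1$. By Lemma 2 we may assume $\|u_j\|_{L^1(2P)}\le C$. Along a subsequence, the metrics converge uniformly to a constant metric $\omega_\infty$. Since the Laplacians have bounded mass, we may also assume that $u_j\to u$ in $L^1_{\rm loc}(2P)$. The limit is $m$-sh for $\omega_\infty$.

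Weak convergence of $\Delta_{\omega_j}u_j$ gives $\limsup\mu_j(3Q)\le C\mu(4Q)$. After a uniformly bounded linear change of coordinates, Proposition 6 applies to $u$. Since $\kappa^{2-2n}\mu(4Q)\le C\inf_Qt_{C\kappa}$, we obtain
$$\sum_{Q\in\mathcal D_\kappa(P)}\big(\kappa^{a+2-2n}\mu(4Q)\big)^q\le C\kappa^{-\varepsilon}.$$
The constant is independent of $\kappa$ and of the sequence, which proves the claim.

Now fix $\kappa$ with $C_1\le\kappa^{-\varepsilon}$, and iterate the claim. A bounded number of dyadic generations remains at either end, and these cost only a constant. This gives the estimate with exponent $2\varepsilon$. ∎

## 5. Sparse clusters

### Barriers

Fix $b$ with $\max(0,a-1)<b<a$. Let $|\cdot|_y$ be the norm defined by $\omega(y)$. Put
$$d=(|z-y|_y^2+s^2)^{1/2},\qquad G_{y,s}=-d^{-a}-d^{-b}.$$
For $\gamma>0$, the eigenvalues of $A(-d^{-\gamma})$ relative to $\omega(y)$ are
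$$\frac\gamma2\,d^{-\gamma-2}\Big(1,\dots,1,\ 1-\big(1+\tfrac\gamma2\big)\frac{|z-y|_y^2}{d^2}\Big).$$
The vector $(1,\dots,1,1-t)$ is interior to $\Gamma$ for $t<n/m=1+a/2$, and lies on $\partial\Gamma$ for $t=n/m$. So $A(-d^{-a})\in\Gamma$, while $A(-d^{-b})$ has distance at least $cd^{-b-2}$ from the complement of $\Gamma$. Replacing $\omega(y)$ by $\omega(z)$ produces an error $O(d^{-a-1})=o(d^{-b-2})$. Therefore, for small $d>0$:

- **(B1)** $G_{y,s}$ is $m$-sh.
- **(B2)** $\sigma_m(G_{y,s})\ge cs^{-2n}$ on the cube of side $s$ centred at $y$.
- **(B3)** For $s=0$, the function $H=-d^{-a}+d^{-b}$ satisfies $A(H)(z)\notin\Gamma_{\omega(z)}$.

For (B3), note that otherwise $A(-d^{-a})$ would be interior to $\Gamma_{\omega(y)}$.

Fix a point $x$, and write $G=G_{x,0}$ and $D_r=\{|z-x|_x<r\}$. The next lemma raises a function outside a ball without changing it inside.

**Lemma 8.** There are $c_0,d_0\in(0,1)$ with the following property. Let $3r<\rho\le d_0$ and $M>0$. Let $v$ be smooth, negative and $m$-sh on $\overline D_\rho$, with
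$$v>MG\ \text{ on }\overline D_\rho\setminus D_r,\qquad r^{a-2n}\int_{D_{3r}}|v|\le c_0M.$$
Then there is a smooth negative $m$-sh function $v'\ge v$ on $\overline D_\rho$ such that $v'=v$ on $D_r$ and $v'>(1-c_0)MG$ outside $D_{2r}$.

*Proof.* Choose linear coordinates $\zeta$ in which $D_r$ is the unit ball. Replace $v$ by $r^av/M$ and $G$ by $r^aG=-|\zeta|^{-a}-r^{a-b}|\zeta|^{-b}$. On $S=\{1\le|\zeta|\le3\}$, the rescaled metric is $\beta+O(r)$.

Let $Y\ge0$ have trace $1$. The matrix $A(-|\zeta|^{-a})$ is not semipositive, so by Lemma 1 it shares no face with $Y$. Their sum is therefore interior to $\Gamma$. By compactness there is $\delta>0$ such that
$$A(-|\zeta|^{-a})+Y+W\in\Gamma_\omega\quad\text{on }S,\qquad\text{if }Y\ge0,\ \operatorname{tr}Y\ge1,\ |W|\le\delta,\tag{10}$$
provided $d_0$ is small. The case $\operatorname{tr}Y>1$ follows from the case $\operatorname{tr}Y=1$ by adding a semipositive matrix.

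Fix a cutoff $0\le\xi\le1$, supported in the interior of $S$, with $\xi=1$ on $|\zeta|=2$. Fix $c>0$ with $3c|A(\xi)|\le\delta/2$ and $3c\le3^{-a}/2$.

The compact set $E=S\cap\{v\le-3^{-a}/4\}$ has volume at most $Cc_0$. Choose a smooth $f>0$ on $\overline B_3$ with $f\ge1$ on $E$ and $\int f\le2Cc_0$. By [CNS] there is a convex $\psi\in C^\infty(\overline B_3)$ with $\det D^2\psi=f$ and zero boundary values. Alexandrov's maximum principle gives $|\psi|\le C(\int f)^{1/2n}$. So $-c\le\psi\le0$ if $c_0<c$ is small enough. Also $A(\psi)\ge0$, and $\operatorname{tr}A(\psi)\ge1$ on $E$ by the arithmetic–geometric mean inequality.

Put $\phi=G+3c\xi+\psi$ on $S$. It has three properties.

- On $E$ we have $A(\phi)\in\Gamma_\omega$, by (10), if $d_0$ is small.
- We have $\phi\le-3^{-a}/2$, so $v>\phi+3^{-a}/4$ on $S\setminus E$.
- Near $\partial S$ we have $\phi\le G<v$.

Let $v_1=\widetilde\max(v,\phi)$ on $S$, and $v_1=v$ elsewhere. By these properties, $v_1$ is smooth, negative and $m$-sh. On $|\zeta|=2$ we have $v_1\ge G+2c>(1-c)G$, since $|G|<2$ there. Finally, take $v'=v_1$ for $|\zeta|\le2$ and $v'=\widetilde\max(v_1,(1-c)G)$ for $|\zeta|\ge2$. ∎

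**Lemma 9.** There are constants $L$ and $C$, depending only on $n$ and $m$, with the following property. Let $N\geq1$, let $R\ge(2N)^L$ be a power of $2$, and suppose $\ell=\ell(P)\le1/R$. Let $P'\in\mathcal D_{\ell/R}(P)$. If $Q_i\in\mathcal D_s(P')$ are at most $N$ cubes at mutual distance at least $Rs$, then
$$\sum_i\Theta(Q_i)^m\le C\,\Theta(P)^m.$$

*Proof.* No constant below depends on $L$, which we take large. Put $\theta_i=\Theta(Q_i)$ and $\theta=\max\theta_i$, and assume $\theta>0$. Discard the cubes with $\theta_i<\theta/N$. This changes the sum by at most a factor $2$.

Let $x$ be the centre of $P'$ and $y_i$ the centre of $Q_i$. Then $\overline D_{\ell/4}\subset2P$. By Lemma 2 we may assume
$$u<0\ \text{ on }2P,\qquad \ell^{a-2n}\int_{2P}|u|\le C\Theta(P).$$

*Step 1: averages at smaller scales.* We claim that
$$r^{a-2n}\int_{D_{3r}}|u|\le C_1\Theta(P)\qquad(r\le\ell/64).\tag{11}$$
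Let $\lambda=\min_{\overline D_r}|u|$, and let $H$ be the function in (B3) centred at $x$. The inequality
$$u\le\lambda r^a\big(H-H|_{\partial D_{\ell/4}}\big)$$
holds on the boundary of $D_{\ell/4}\setminus\overline D_r$. By (B3), the difference of the two sides has no interior maximum, so the inequality holds throughout. Thus $u\le-c\lambda r^a\ell^{-a}$ on $D_{\ell/8}\setminus D_{\ell/16}$. Hence $\lambda r^a\le C\Theta(P)$, and (2) gives (11).

*Step 2: inserting poles.* By (1) and (2), $u\le-c_1\theta_is^{-a}$ on $\overline Q_i$. Put
$$g=\frac{c_1}4\sum_i\theta_iG_{y_i,s}.$$
This function is $m$-sh by (B1). On $\overline Q_i$,
$$|g|\le\frac{c_1}4\big(2+CN^2R^{-a}\big)\theta_is^{-a}<|u|.$$
So $v_0=\widetilde\max(u,g)$ is smooth, negative and $m$-sh on $\overline D_{\ell/4}$, and it equals $g$ on each $Q_i$. By (B2) and superadditivity,
$$\int_{P'}\sigma_m(v_0)\ge c\sum_i\theta_i^m.\tag{12}$$

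*Step 3: raising the function away from the cluster.* Choose $r_0=C\ell/R$ with $P'\subset D_{r_0/4}$. Outside $D_{r_0}$ we have $v_0\ge g>M_0G$, where $M_0=CN\theta$. Put $r_j=2^jr_0$ and $M_j=(1-c_0)^jM_0$.

Apply Lemma 8 repeatedly, as long as $r_j\le\ell/64$ and $c_0M_j\ge C_1\Theta(P)$. Its integral hypothesis follows from (11), since every function obtained lies between $u$ and $0$. When the process stops, we have a smooth $m$-sh function $v$ such that $g\le v<0$, $v=v_0$ on $P'$, and $v>MG$ outside $D_{\ell/32}$. Here
$$M\le C\Theta(P)+CN\theta R^{-\gamma},\qquad\gamma=-\log_2(1-c_0)>0.\tag{13}$$

*Step 4: bounding the mass.* Apply (3) with a cutoff that equals $1$ on $D_{\ell/16}$ and is supported in $D_{\ell/8}$. Near the support of its derivatives, $|v|\le CM\ell^{-a}$. Using (4) there, together with $am=2n-2m$, we get
$$\int_{P'}\sigma_m(v)\le CM^m+C\int_{D_{\ell/8}}|v|\,\sigma_{m-1}(v).\tag{14}$$

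To bound the last integral, put $\delta(z)=s+\min_i|z-y_i|$. Then $|v|\le|g|\le CN\theta\delta^{-a}$. For each dyadic $d\le C\ell$, cover $D_{\ell/8}\cap\{d\le\delta<2d\}$ by $CN$ balls of radius $cd$ centred in that set. By (4), each ball contributes at most
$$C(N\theta d^{-a})^md^{2n-2m+2}=C(N\theta)^md^2.$$
The integral is therefore at most $CN^{m+1}\theta^m\ell^2$. Combining this with (12)–(14) gives
$$\sum_i\theta_i^m\le C\Theta(P)^m+C\big(N^mR^{-m\gamma}+N^{m+1}R^{-2}\big)\theta^m.$$
For large $L$, the last term is absorbed by the left side. ∎

## 6. Removing the loss

**Theorem 10.** For $q>q_0$ there is $C=C(n,m,q)$ such that, for all dyadic $s\le\ell(P)$,
$$\sum_{Q\in\mathcal D_s(P)}\Theta(Q)^q\le C\,\Theta(P)^q.$$

*Proof.* Normalize so that $\ell(P)=\Theta(P)=1$. Fix $\theta>0$. Let $\mathcal S$ be the family of $Q\in\mathcal D_s(P)$ with $\Theta(Q)\ge\theta$, and suppose $N=\#\mathcal S\ge1$. Let $R$ be the least power of $2$ with $R\ge(2N)^L$. We show that, for every integer $J\ge3$ and every $\varepsilon>0$,
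$$N^{1-2/J}\theta^q\le C_{J,\varepsilon}\,R^{(2J+1)\varepsilon}.\tag{15}$$
If $s\ge R^{-2J-1}$, this follows from Proposition 7. So assume $s<R^{-2J-1}$.

*A selection procedure.* Take a subfamily of $\mathcal S$ and dyadic scales $r_j=r_0R^j\in[s,1]$, for $0\le j\le J$. Call a cube *occupied* if it contains a member of the subfamily. For a member $Q$, let $n_j(Q)$ count the members in its ancestor of side $r_j$. Since $1\le n_0\le\dots\le n_J\le N$, some $j<J$ satisfies $n_{j+1}\le N^{1/J}n_j$. One value of $j$ works for at least a fraction $1/J$ of the members.

For this $j$, in each cube of side $r_{j+1}$ keep only the members lying in one most populated subcube of side $r_j$. Then keep only the most populated of the $2^{2n}$ parity classes of cubes of side $r_{j+1}$. At least a fraction $2^{-2n}J^{-1}N^{-1/J}$ of the members survives. Each occupied cube of side $r_{j+1}$ now has exactly one occupied subcube of side $r_j$, and these subcubes are at mutual distance at least $Rr_j$.

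Apply this procedure first with $r_0=s$, and then with $r_0=R^{-J-1}$. We obtain a subfamily $\mathcal S'$ with $\#\mathcal S'\ge c_JN^{1-2/J}$, and scales
$$s\le s'\le sR^{J-1},\qquad R^{-J}\le\ell\le R^{-1},$$
with two properties:

- The occupied cubes $Q'$ of side $s'$ are at mutual distance at least $Rs'$.
- Each occupied cube $Q''$ of side $\ell$ has just one occupied subcube of side $\ell/R$.

Note that $s'\le\ell/R$, so Lemma 9 applies in each $Q''$. Use Proposition 7 from scale $s$ to $s'$, then Lemma 9 together with $q\ge m$, and then Proposition 7 from scale $\ell$ to $1$:
$$\#\mathcal S'\,\theta^q\le CR^{J\varepsilon}\sum_{Q'}\Theta(Q')^q\le CR^{J\varepsilon}\sum_{Q''}\Theta(Q'')^q\le CR^{2J\varepsilon}.$$
This proves (15).

Since $R\le2(2N)^L$, choosing first $J$ large and then $\varepsilon$ small gives $N\le C\theta^{-q'}$ for any $q'>q$. As $q>q_0$ was arbitrary, this holds for every $q'>q_0$. In particular, all $\Theta(Q)$ are bounded by a constant. Now take $q_0<q'<q$ and sum over dyadic values of $\theta$. ∎

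The function $\log|z_1|$ shows that Theorem 10 fails for $q<q_0$.

## 7. Proof of Theorem A

By covering, rescaling and decreasing approximation, it suffices to prove the estimates on a unit cube $P$, for smooth $u$ with $\|u\|_{L^1(4P)}\le1$. The estimates pass to the limit because $u$ is bounded above by (1), and $\{u<-t\}$ is the increasing union of the corresponding sets of the approximants. The gradient bound passes by weak compactness.

By (1), $\Theta(P)\le C$. For $x\in P$, let $\theta_j(x)=\Theta(Q)$, where $Q$ is the dyadic cube of side $2^{-j}$ containing $x$. Write $u$ as the Newton potential of $1_{3P}\Delta u$ plus a harmonic function. Since $|\Delta u|\,dV\le C\mu$, we get on $P$
$$|u|\le C+C\sum_{j\ge0}2^{ja}\theta_j,\qquad|\nabla u|\le C+C\sum_{j\ge0}2^{j(a+1)}\theta_j.\tag{16}$$

*Part 1.* Since $\alpha>2n-2$, we can choose $q$ with $q_0<q<\alpha/a$. Theorem 10 gives
$$\theta_j\le C,\qquad\|\theta_j\|_{L^q(P,\nu)}\le C2^{-j\alpha/q}.$$
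Only large $t$ needs consideration. Choose $k$ with $2^{ka}$ comparable to a small multiple of $t$, so that the constant and the terms $j\le k$ in the bound for $|u|$ total at most $t/2$. The remaining sum has $L^q(\nu)$ norm at most $C2^{k(a-\alpha/q)}$. Chebyshev's inequality gives
$$\nu(P\cap\{|u|>t\})\le Ct^{-q}2^{k(aq-\alpha)}\le Ct^{-\alpha/a}.$$
For Lebesgue measure, $\alpha/a=2n/a=nm/(n-m)$.

*Part 2.* The cubes $3Q$ of a given side have bounded overlap, so $\|2^{ja}\theta_j\|_{L^1}\le C2^{-2j}$. For $q_1>q_0$, Theorem 10 gives $\|2^{ja}\theta_j\|_{L^{q_1}}\le C2^{-j(2n/q_1-a)}$. As $q_1\downarrow q_0$, the exponent $2n/q_1-a$ tends to $2/q_0$. By Hölder's inequality, for every $\varepsilon>0$,
$$\|2^{ja}\theta_j\|_{L^q}\le C2^{-j(2/q-\varepsilon)}\qquad(1\le q\le q_0).$$
Since $q_0>2$, the second series in (16) converges in $L^q$ for every $1\le q<2$. ∎

## 8. Proof of Theorem B

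We use four results from [Lu], numbered as in the arXiv version.

- **(a)** The relative extremal function $h$ of a compact set $E$ belongs to $\mathcal E_m^0$, equals $-1$ almost everywhere on $E$, and satisfies $\int H_m(h)=\operatorname{Cap}_m(E)$ (§2.1).
- **(b)** For $u\in\mathcal E_m^0$, we have $t^m\operatorname{Cap}_m(\{u<-2t\})\le\int_{\{u<-t\}}H_m(u)$ (proof of Lemma 7.1).
- **(c)** Every $u\in\mathcal E_m^p$ is the decreasing limit of functions $u_j\in\mathcal E_m^0$ with $e_p(u_j)\to e_p(u)<\infty$ (Proposition 6.1).
- **(d)** If a positive Radon measure $\nu$ satisfies $\mathcal E_m^p\subset L^p(\nu)$, then $\nu=H_m(u)$ for a unique $u\in\mathcal E_m^p$ (Theorem 5.4).

*Part 1.* By inner regularity of volume, we may take $E$ compact. By dilation invariance, we may assume $\Omega\subset B_{1/2}$. Put $\kappa=\operatorname{Cap}_m(E,B_1)\le\operatorname{Cap}_m(E,\Omega)$, and let $h$ be the extremal function of $E$ in $B_1$.

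Testing the capacity with $|z|^2$ gives $|F|\le C\operatorname{Cap}_m(F,B_1)$ for all Borel $F\subset B_1$. So (a) and (b) give $|\{h<-2t\}|\le C\min(1,\kappa t^{-m})$. Since $m\ge2$, integration yields $\|h\|_{L^1}\le C\kappa^{1/m}$. By Theorem A,
$$|E|\le|\overline B_{1/2}\cap\{|h|>1/2\}|\le C\|h\|_{L^1}^{nm/(n-m)}\le C\kappa^{n/(n-m)}.$$

*Part 2.* Let $u\in\mathcal E_m^0$ and $V(t)=|\{u<-t\}|$. By Part 1 and (b),
$$\int_0^\infty t^{m+p-1}V(2t)^{1-m/n}\,dt\le C\int_0^\infty t^{p-1}\int_{\{u<-t\}}H_m(u)\,dt=\frac Cp\,e_p(u).$$
Since $1-m/n=(m+p)/r$, the left side is a constant multiple of $\|u\|_{L^{r,m+p}}^{m+p}$. This Lorentz space embeds in $L^r$, because $m+p<r$. By (c) and monotone convergence, the inequality extends to $\mathcal E_m^p$.

*Part 3.* For the stated $p$, we have
$$r=\frac{n(m+p)}{n-m}=\frac{ps}{s-1}=\frac{nms}{n-ms}.$$
By Hölder's inequality and Part 2, $\int(-v)^pf\le\|f\|_s\|v\|_r^p<\infty$ for every $v\in\mathcal E_m^p$. So (d) gives a unique solution $u\in\mathcal E_m^p$. Finally,
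$$\|u\|_r^{m+p}\le Ce_p(u)=C\int(-u)^pf\le C\|f\|_s\|u\|_r^p,$$
which is the stated bound. ∎
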